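\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem*{question}{Question}

\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\Cb}{\mathbb C}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Xb}{\mathbb X}
\newcommand{\Yb}{\mathbb Y}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Cc}{\mathcal C}
\newcommand{\gf}{\mathfrak g}
\newcommand{\nf}{\mathfrak n}
\newcommand{\vf}{\mathfrak v}
\newcommand{\mf}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
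\newcommand{\Oc}{\overline\Omega}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\left\langle#1\right\rangle}

\begin{document}

\title[Quasi-isometric rigidity for convex domains]{Quasi-isometric rigidity for the complex geometry of convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an irreducible bounded symmetric domain of rank at least two is determined, among all convex domains, by the large scale geometry of its Kobayashi distance. Every quasi-isometry onto a convex domain is within bounded distance of a biholomorphism or an anti-biholomorphism. No boundary regularity, group action, or smallness of the distortion is assumed.

It follows that a bounded convex domain quasi-isometric to such a symmetric domain is an affine image of it. A second consequence is that the coarse geometry of one large Kobayashi ball determines, up to a small error, every continuous biholomorphic invariant at its center.
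\end{abstract}

\maketitle

\section{Introduction}

How much of the shape of a domain can be recovered from approximate knowledge of its intrinsic geometry? Zimmer~\cite{Z16} showed that a smoothly bounded convex domain is strongly pseudoconvex as soon as its complex geometry near the boundary is close enough to that of the unit ball. He later lowered the regularity to $C^{2,\alpha}$~\cite{Z19}, and the $C^2$ version is false~\cite{FW}. Qin~\cite{Q} recently removed convexity when the squeezing function tends to one.

These results need a regular boundary and a very accurate comparison with the model. We ask what remains when both hypotheses are dropped.

\begin{question}
Let $D$ be a bounded symmetric domain and let $\Omega$ be a convex domain. If their Kobayashi distances agree up to bounded multiplicative and additive errors, what can be said about $\Omega$?
\end{question}

For the ball there is no rigidity: by the estimates of Balogh and Bonk~\cite{BB}, every small smooth perturbation of the ball is quasi-isometric to it. We show that every other irreducible symmetric domain is rigid. Two applications come first, and the general result is Theorem~\ref{thm:main}.

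\subsection{Bounded convex domains}

A map $\Phi:X\to Y$ of metric spaces is an \emph{$L$-quasi-isometry} if its image is $L$-dense and
\[
L^{-1}d(x,y)-L\le d(\Phi x,\Phi y)\le Ld(x,y)+L .
\]
Domains always carry their Kobayashi distance.

\begin{theorem}\label{thm:bounded}(see Section~\ref{sec:applications})
Let $D$ be an irreducible bounded symmetric domain of rank at least two. A bounded convex domain is quasi-isometric to $D$ if and only if it is complex affinely equivalent to the Harish-Chandra realization of $D$.
\end{theorem}

\begin{example}
Let $p,q\ge2$. If the unit ball of a finite dimensional complex normed space is quasi-isometric to the operator norm ball of $p\times q$ matrices, then the two normed spaces are linearly isometric. More generally, any convex perturbation of the matrix ball that is not an affine image of it has a different quasi-isometry type, however small the perturbation is.
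\end{example}

\subsection{Intrinsic functions}

As in~\cite{Z16}, $\Xb_d$ denotes the space of convex domains in $\Cb^d$ without complex lines, with the local Hausdorff topology, and $\Xb_{d,0}$ denotes the space of such domains with a base point. A function on $\Xb_{d,0}$ is \emph{intrinsic} if it is invariant under biholomorphisms of pointed domains.

\begin{theorem}\label{thm:local}(see Section~\ref{sec:applications})
Let $D\in\Xb_d$ be an irreducible symmetric domain of rank at least two, let $o\in D$, and let $f:\Xb_{d,0}\to\Rb$ be continuous and intrinsic. For all $L\ge1$ and $\epsilon>0$ there is $R_0$ with the following property. Suppose $(\Omega,x)\in\Xb_{d,0}$, and some ball of radius at least $R_0$ about $o$ admits an $L$-quasi-isometry to a ball about $x$ which sends $o$ to $x$. Then
\[
\abs{f(\Omega,x)-f(D,o)}<\epsilon .
\]
\end{theorem}

\subsection{The general theorem}

\begin{theorem}\label{thm:main}(see Section~\ref{sec:main})
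Let $D$ be an irreducible bounded symmetric domain of rank at least two, and let $\Omega$ be a convex domain containing no complex line. If $\Phi:D\to\Omega$ is an $L$-quasi-isometry, then there is a biholomorphism or anti-biholomorphism $h:D\to\Omega$ with
\[
\sup_{x\in D}K_\Omega(\Phi(x),h(x))\le R(D,L).
\]
\end{theorem}

\begin{remark}\
\begin{enumerate}
\item Neither hypothesis on $D$ can be omitted. Use the perturbed balls above, or their products with a disk.
\item The Bergman and Kobayashi metrics of a convex domain are comparable~\cite{F89}, so either one may be used.
\end{enumerate}
\end{remark}

The closest earlier results are two extreme cases. Kleiner and Leeb~\cite{KL}, and by another method Eskin and Farb~\cite{EF}, proved the theorem when $\Omega=D$. Mok and Tsai~\cite{MT} classified the convex domains that are already known to be \emph{biholomorphic} to $D$. We use both results.

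Theorem~\ref{thm:main} is also an analogue of Siu's strong rigidity theorem~\cite{Siu}, with a quasi-isometry in place of a homotopy equivalence of compact quotients. In contrast with that theorem, and with Frankel's theorem on divisible convex domains~\cite{F89b}, no automorphisms of $\Omega$ are given.

\subsection{Outline of proof}

We use affine rescaling as in~\cite{F89,Z16}, but rescale the quasi-isometry together with the domain. This produces a compact space on which $G=\Aut(D)^0$ acts. The first half of the proof (Sections~\ref{sec:rank} and~\ref{sec:rescaled}) shows that every measure invariant under an Iwasawa subgroup $AN$ is carried by copies of $D$. Thus the theorem holds for most rescalings.

The second half returns to $\Omega$. In Section~\ref{sec:boundary} we obtain a measurable map from the Shilov boundary of $D$ to $\Oc$. It sends the boundary of almost every rank one face into an affine subspace of the same dimension as the face. In Section~\ref{sec:lines} we view this as a functional equation, and show that the map extends holomorphically to almost every such face. Its Poisson integral is the map $h$.

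Several ideas are borrowed. Boundary values on faces are central in~\cite{MT}. Passing from invariant measures to uniform estimates is the strategy of Brown, Fisher, and Hurtado~\cite{BFH}. Obtaining invariance from commutators of root groups is familiar from measure rigidity~\cite{EK}. Smoothing a functional equation by averaging is a method developed by J\'arai~\cite{J}.

\subsection{Notations}

\begin{enumerate}
\item $K=K_\Omega$ is the Kobayashi distance, and $\norm v_x=k_\Omega(x;v)$ is the Kobayashi metric.
\item $\ell'$ is the linear part of an affine function $\ell$.
\item $a\asymp b$ means that $a/b$ is bounded above and below by positive constants.
\end{enumerate}

\section{The space of quasi-isometries}

\subsection{Convex domains}

Let $\Omega\in\Xb_d$. Then $K$ is a proper geodesic distance, and $\norm\cdot_x$ is a norm. Both vary continuously on $\Xb_d$, and $\Aff(\Cb^d)$ acts properly and cocompactly on $\Xb_{d,0}$; see~\cite{F89} and~\cite[Section 2]{Z16}.

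Call a complex affine function $\ell$ \emph{positive} if $\Real\ell\ge0$ on $\Omega$. If $\delta(x;v)$ is the distance from $x$ to $\partial\Omega$ inside $x+\Cb v$, then
\[
\abs v/2\delta(x;v)\le\norm v_x\le\abs v/\delta(x;v).
\]
This estimate, supporting hyperplanes, and the Schwarz lemma give the following facts.
\begin{itemize}
\item[(C1)] If $\norm v_x<1/2$, then $x+v\in\Omega$. If $\norm v_x\le1/4$, then $K(x,x+v)\le1$.
\item[(C2)] Positive functions satisfy $\abs{\ell'(v)}\le2\Real\ell(x)\norm v_x$. Given $x$ and $v$, some positive $\ell$ has $\ell(x)=1$ and $\abs{\ell'(v)}\ge\norm v_x$.
\item[(C3)] For convex combinations, $K(\sum s_jx_j,\sum s_jy_j)\le\max K(x_j,y_j)$.
\item[(C4)] If $K(x,y)\le R$, then $\norm\cdot_x\le2e^{2R}\norm\cdot_y$ and $\norm{x-y}_x\le e^{2R}$. Moreover, $x+v\in\Oc$ implies $y+e^{-2R}v\in\Oc$.
\end{itemize}

The \emph{recession cone} is $\{v:\Omega+v\subset\Omega\}$, and $V(\Omega)$ denotes the largest real subspace in it. We call $\Omega$ a \emph{tube} if $\dim_\Rb V(\Omega)=d$.

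A vector $c$ is \emph{$\kappa$-sectorial} if $e^{i\theta}c$ is in the recession cone for $\abs\theta\le\kappa$. It is \emph{sectorial} if this holds for some $\kappa>0$. In that case the curves $s\mapsto x+e^sc$, $x\in\Omega$, are $\pi/4\kappa$-Lipschitz. Also $\Real\ell'(c)\ge\sin\kappa\abs{\ell'(c)}$ for all positive $\ell$.

\subsection{Symmetric domains}\label{subsec:symmetric}

The facts in this subsection are standard; see~\cite{FK,Sat,WK}. Let $r\ge2$ be the rank of $D$. We use the Siegel realization
\[
D=\{(Z,\zeta)\in J_\Cb\oplus W:\Imag Z-B(\zeta,\zeta)\in P\}\subset\Cb^d .
\]
Here $J$ is a simple Euclidean Jordan algebra with open cone $P$, Jordan frame $e_1,\dots,e_r$ and identity $e$. The map $B$ is $P$-positive Hermitian, and $\dim W=rb$. Put $o=(ie,0)$.

Let $G=\Aut(D)^0$. The Iwasawa subgroup $AN$ acts affinely and simply transitively. We write $A=\{a_t:t\in\Rb^r\}$ and let $\eps_i$ be the coordinates on $\Rb^r$. The group $A$ acts linearly, with weights $\eps_i+\eps_j$ on $J$ and $\eps_i$ on $W=\bigoplus W_i$. The positive roots are $\eps_i\pm\eps_j$ $(i<j)$, $2\eps_i$, and, if $b>0$, $\eps_i$. Let $U_\alpha=\exp(\gf_\alpha+\gf_{2\alpha})$.

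We identify $J$ with the algebra of real translations $\bigoplus\gf_{\eps_i+\eps_j}$. Then $N=N_1N_0$, where $N_1$ has Lie algebra $\nf_1=J\oplus\bigoplus\gf_{\eps_i}$, and $N_0$ is generated by the $U_{\eps_i-\eps_j}$, $i<j$. The normalizer of $J$ is the affine automorphism group of $D$. The centralizer of $J$ in $\gf$ is $\mf\oplus\nf_1$, where $\mf$ consists of linear vector fields which are zero on $J$ and skew-Hermitian on $W$.

Let $\Sc$ be the compact Shilov boundary. It contains $\Sc_0=\{\Imag Z=B(\zeta,\zeta)\}$ as an open subset of full measure. Put $\xi_0=0\in\Sc_0$ and $\Pi_0=\Cb e_r\oplus W_r$. The closure $\Lambda_0$ of $\Pi_0\cap\Sc_0$ is the boundary of a face of $D$ isomorphic to the ball in $\Cb^{b+1}$. It is an orbit of the group $G_0$ generated by $U_{\pm\eps_r}$.

We call the $G$-translates of $\Lambda_0$ \emph{lines}. The group $G$ is transitive on pairs $\xi\in\Lambda$, and the affine automorphisms are transitive on those with $\xi\in\Sc_0$. The stabilizers of $\xi_0$ and $\Lambda_0$ are distinct maximal parabolic subgroups. Any two points of $\Sc_0$ are joined by a chain of lines with vertices in $\Sc_0$.

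\begin{lemma}\label{lem:cone}
Let $P'\subset J$ be open and convex with $0\in\overline{P'}$. Suppose that $\ip{p,\cdot}$ has no zero on $P'$ for a dense set of primitive idempotents $p$. Suppose also that, for a dense set of such $p$, one of $\pm p$ is a recession direction of $P'$. Then $P'=\pm P$.
\end{lemma}

\begin{proof}
The first condition passes to all $p$. The set of primitive idempotents is connected, so the sign is constant and $P'\subset\pm P$. The second condition gives the other inclusion.
\end{proof}

We need three results on the coarse geometry of $D$.
\begin{itemize}
\item[(G1)] Every $L$-quasi-isometry $D\to D$ is within a distance depending only on $L$ of a unique isometry of the Bergman metric~\cite{KL}. Such an isometry is holomorphic or anti-holomorphic.
\item[(G2)] Compact subsets of asymptotic cones of $D$ have topological dimension at most $r$~\cite{K}.
\item[(G3)] Suppose the image of a quasi-isometric embedding $\Rb^r\to D$ is at sublinear distance from a maximal flat. Then its Hausdorff distance from that flat is bounded in terms of the quasi-isometry constants~\cite{LS}.
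\end{itemize}

\subsection{Rescaling}

Let $\Phi:D\to\Omega$ be a quasi-isometry. Interpolate its values on a net by a Lipschitz partition of unity. By (C3) and (C4), this gives a Lipschitz map at bounded distance from $\Phi$. So we may assume that $\Phi$ is Lipschitz, and similarly that it has a continuous quasi-inverse.

By (C3), the linear homotopy between continuous quasi-isometries at bounded distance is proper. Hence $\Phi$ is a proper homotopy equivalence. In particular $\dim\Omega=d$.

Fix $L$. Let $\Yb$ be the set of pairs $\omega=(\Omega,\Phi)$, modulo $\Aff(\Cb^d)$, where $\Omega\in\Xb_d$ and $\Phi:D\to\Omega$ is an $L$-Lipschitz $L$-quasi-isometry. Representatives converge if the domains converge in $\Xb_d$ and the maps converge locally uniformly. By cocompactness and the Arzel\`a--Ascoli theorem, $\Yb$ is compact and metrizable. The group $G$ acts on it by $\omega g=(\Omega,\Phi\circ g)$.

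By (G1), there is a homomorphism $\iota_\omega$ from $\Aut(\Omega)$ to the isometry group of $D$ such that $\varphi\circ\Phi$ and $\Phi\circ\iota_\omega(\varphi)$ are uniformly close. It is locally bounded and has closed graph, so it is continuous. We use the same letter for its derivative.

On $V(\Omega)$ the map $\iota_\omega$ is injective, and $\iota_{\omega g}=\Ad(g^{-1})\iota_\omega$. The relation $X=\iota_\omega v$ is preserved under limits. Hence compactness of $\Yb$ gives
\begin{equation}\label{eq:iota}
\norm v_{\Phi(go)}\asymp\abs{\Ad(g^{-1})\iota_\omega v}\qquad(v\in V(\Omega),\ g\in G).
\end{equation}

\begin{definition}
A point $(\Omega,\Phi)\in\Yb$ is \emph{standard} if $\Phi$ is at bounded distance from a map $h$ with the following properties: $h$ is a polynomial automorphism of $\Cb^d$ or the complex conjugate of one, $h^{\pm1}$ have degree at most two, and $h(D)=\Omega$.
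\end{definition}

By (G1) the bound is uniform. So the standard points form a closed set.

\section{Consequences of the rank}\label{sec:rank}

In this section $(\Omega,\Phi)\in\Yb$. Nonconstant positive functions $\ell_1,\dots,\ell_m$ are \emph{independent} if there are $T_n\to\infty$, constants $b_{n,i}$, and uniformly Lipschitz maps $H_n:[0,T_n]^m\to\Omega$ such that, uniformly in $s$,
\begin{equation}\label{eq:indep}
\log\Real\ell_i(H_n(s))=s_i+b_{n,i}+o(T_n).
\end{equation}

\begin{lemma}\label{lem:rank}
Let $\ell_1,\dots,\ell_r$ be nonconstant positive functions, and let $H_n:[0,T_n]^r\times[0,T_n]\to\Omega$ be uniformly Lipschitz. Suppose $H_n(\cdot,\sigma)$ satisfies \eqref{eq:indep} uniformly in $\sigma$, with the same constants $b_{n,i}$. Then
\[
\sup_sK(H_n(s,0),H_n(s,T_n))=o(T_n).
\]
\end{lemma}

\begin{proof}
Suppose not, and pass to an asymptotic cone with scales $T_n$. We obtain a continuous map $H$ from $[0,1]^{r+1}$ to the cone, with $H(s_0,0)\ne H(s_0,1)$ for some interior $s_0$. By (C2), the functions $\log\Real\ell_i$ give a continuous map $\pi$ from the cone to $\Rb^r$ with $\pi H(s,\sigma)=s$.

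Let $\rho$ be the distance from $H(s_0,0)$. Choose a small cube $I$ about $s_0$ and a number $a$ such that $\rho H(s,0)<a<\rho H(s,1)$ on $I$. By the Poincar\'e--Miranda theorem, every map uniformly close to $(\pi,\rho)$ on $H(I\times[0,1])$ takes the value $(s_0,a)$. So this compact set has dimension at least $r+1$. This contradicts (G2).
\end{proof}

\begin{lemma}\label{lem:indep}
No $r+1$ positive functions are independent. If $\ell_1,\dots,\ell_r$ are independent, then the $\ell_i'$ do not all vanish on a nonzero sectorial vector.
\end{lemma}

\begin{proof}
The first statement follows from Lemma~\ref{lem:rank} and (C2). For the second, suppose $c$ is such a vector, and choose a positive $\ell$ with $\Real\ell'(c)>0$. For sufficiently large $M_n$, the maps $H_n(s)+M_ne^\sigma c$ show that $\ell_1,\dots,\ell_r,\ell$ are independent.
\end{proof}

A \emph{$\kappa$-system} consists of $\kappa$-sectorial vectors $c_1,\dots,c_r$ and positive functions $\ell_1,\dots,\ell_r$ with $\Real\ell_i'(c_i)=1$ and $\ell_i'(c_j)=0$ for $i\ne j$. The maps $s\mapsto x+\sum e^{s_i}c_i$ show that these $\ell_i$ are independent.

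\begin{lemma}\label{lem:system}
Let $(c_i,\ell_i)$ be a $\kappa$-system and put $c=\sum c_i$.
\begin{enumerate}
\item No nonconstant positive $\ell$ has $\ell'(c_i)=0$ for all $i$. Consequently $\Oc+c\subset\Omega$.
\item Let $x\in\Oc$ with $\Real\ell_i(x)\le1$, and put $x_s=x+e^sc$. There is $C=C(\kappa,L)$ such that $\norm\cdot_{x_s}\le Ce^{-s/C}\norm\cdot_{x_0}$ for $s\ge0$.
\item For each sectorial $w$ we have $\norm w_{x_s}=O(e^{-s})$ as $s\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose $\ell$ exists. Then $K_\infty(y,y')=\inf_{s>0}K(y+sc,y'+sc)$ is unbounded, since it dominates the distance between $\ell(y)$ and $\ell(y')$ in $\ell(\Omega)$. So for arbitrarily large $T$ there are $y,y'$ with $K_\infty(y,y')=T$ and, after translating by a multiple of $c$, $K(y,y')\le2T$. Join them by a $2$-Lipschitz path $\gamma:[0,T]\to\Omega$. For large $M$ depending on $\gamma$, the maps $\gamma(\sigma)+M\sum e^{s_i}c_i$ contradict Lemma~\ref{lem:rank}.

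If a point of $\Oc+c$ were on the boundary, a supporting function there would have $\ell'(c_i)=0$ for all $i$. This proves the second statement.

(2) The norms are nonincreasing in $s$, and $(e^sc_i,e^{-s}\ell_i)$ is again a $\kappa$-system. So it is enough to find $T=T(\kappa,L)$ with $\norm\cdot_{x_T}\le\frac12\norm\cdot_{x_0}$.

Suppose this fails for arbitrarily large $T$. By (C2) there are positive functions $\ell$ with $\ell(x_T)=1$ such that $\ell'$ has norm at least $1/2$ at $x_0$. They satisfy $\Real\ell(x_0)\le1$ and $\Real\ell'(c_i)\le e^{-T}$. The vectors $c_i$ and the forms $\ell_i'$ are bounded at $x_0$. Rescale at $x_0$, adjust imaginary constants, and take a limit in $\Yb$. The result contradicts (1).

(3) Otherwise, rescale along a sequence of points $x_s$ with $e^s\norm w_{x_s}\to\infty$. The systems $(e^sc_i,e^{-s}\ell_i)$ subconverge to a system. The vectors $w/\norm w_{x_s}$ subconverge to a nonzero sectorial vector annihilated by its forms. This contradicts Lemma~\ref{lem:indep}.
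\end{proof}

\section{The rescaled domains}\label{sec:rescaled}

\begin{theorem}\label{thm:measure}
If $\mu$ is an $AN$-invariant probability measure on $\Yb$, then $\mu$-almost every point is standard.
\end{theorem}

We may assume that $\mu$ is ergodic. Recall the Mautner phenomenon: a measurable function invariant under $a_t$ is invariant under $U_\alpha\subset N$ whenever $\alpha(t)\ne0$. In particular $\mu$ is $A$-ergodic.

Throughout this section $\omega$ is $\mu$-generic. By Fubini's theorem, we may assume that $\omega n$ is also generic for almost every $n$ in any given Lie subgroup of $N$. Put $p(t)=\Phi(a_to)$. The ergodic theorem implies:
\begin{itemize}
\item[(E)] If $\mu(\mathcal A)>0$, then each $t$ is within $o(\abs t)$ of some $t'$ with $\omega a_{t'}\in\mathcal A$.
\end{itemize}

\subsection{Lyapunov weights}

Identify points $x$ with $\hat x=(1,x)\in\Cb^{d+1}$, vectors $v$ with $(0,v)$, and affine functions with linear forms on $\Cb^{d+1}$. Extend the Kobayashi norm by
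\[
\norm{(\lambda,v)}_x=\abs\lambda+\norm{v-\lambda x}_x .
\]
The multiplicative ergodic theorem for $A$ (see~\cite{BRW}) gives a finite set of linear forms $\chi$ on $\Rb^r$, called \emph{weights}. It also gives a measurable $A$-invariant splitting $\Cb^{d+1}=\bigoplus E_\chi(\omega)$ such that, uniformly in $v$,
\begin{equation}\label{eq:osel}
\norm v_{p(t)}=e^{o(\abs t)}\sum_\chi e^{-\chi(t)}\abs{v_\chi}.
\end{equation}
Since $\abs\lambda\le\norm{(\lambda,v)}_x$, we have $E_\chi\subset\Cb^d$ for $\chi\ne0$. So $0$ is a weight.

If $u\in U_\alpha$, then $ua_to$ and $a_to$ are at bounded distance on the half-space $\alpha(t)\ge0$. Therefore
\begin{equation}\label{eq:shift}
E_\chi(\omega u)\subset\bigoplus_{s\ge0}E_{\chi+s\alpha}(\omega).
\end{equation}

\begin{lemma}\label{lem:simplex}
The convex hull of the weights is an $r$-simplex with vertices $0,\chi_1,\dots,\chi_r$. For some $\kappa=\kappa(\mu)$ there is a $\kappa$-system with $c_i\in E_{\chi_i}$ in which $\ell_i$ vanishes on $E_\chi$ for all $\chi\ne\chi_i$. Any nonzero sectorial vectors in the $E_{\chi_i}$ form a system with suitable multiples of these $\ell_i$.
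\end{lemma}

\begin{proof}
\textbf{The weights span.} Otherwise they all vanish on some $t$, and we may assume $\alpha(t)>0$ for a positive root $\alpha$. Let $u$ range over a one-parameter subgroup of $\exp\gf_\alpha$. Apply \eqref{eq:osel} to $\omega u$, uniformly for $u$ in a set of positive measure. The points $\Phi(ua_{-st}o)$ then lie in a Euclidean ball of radius $e^{o(s)}$, and their Kobayashi unit balls contain Euclidean balls of radius $e^{-o(s)}$. But a constant times $e^{s\alpha(t)}$ of these unit balls are pairwise disjoint. Comparing volumes gives a contradiction.

\textbf{Vertices give sectorial vectors.} Let $\chi\ne0$ be a vertex. Choose $t$ with $\chi(t)=1>\chi'(t)$ for all other weights $\chi'$. By (E) there are $M=M(\mu)$ and $t_s=st+o(s)$ such that the projection onto $E_\chi$ has norm at most $M$ at $p(t_s)$.

Let $w_s$ be the projection of $\hat p(t_s)$. Let $v_s\in E_\chi$ be a unit vector at $p(t_s)$ of maximal Euclidean length. Then $\abs{w_s}\le M\abs{v_s}$, and the other components of $\hat p(t_s)$ are $o(\abs{v_s})$. Divide by $\abs{v_s}$ and pass to limits $w$ and $v\neq0$. By (C1), the recession cone contains $w+\lambda v$ and $w+\lambda w/M$ for $\abs\lambda<1/2$. It contains no complex line, so $w\ne0$. Thus $w$ is $\kappa$-sectorial, with $\kappa$ depending only on $M$.

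\textbf{Vertices give positive functions.} Fix a nonzero $v\in E_\chi$ and apply (C2) to $v$ at $p(-st)$. The resulting functions have norm at most $2$ at that point. By \eqref{eq:osel}, after Euclidean normalization they subconverge to a nonzero positive $\ell$ which vanishes on every other $E_{\chi'}$. By (C2) and \eqref{eq:osel},
\begin{equation}\label{eq:growth}
\log\Real\ell(p(t'))=\chi(t')+o(\abs{t'})\qquad(t'\in\Rb^r).
\end{equation}

Now let $\chi_1,\dots,\chi_m$ be the nonzero vertices, with corresponding $t^1,\dots,t^m$ and $\ell_1,\dots,\ell_m$. For small $\eta>0$, consider
\[
\frac1m\sum_jp(s_jt^j),\qquad s\in[T,(1+\eta)T]^m .
\]
By (C3) and \eqref{eq:growth}, these maps show that the $\ell_i$ are independent. Lemma~\ref{lem:indep} gives $m\le r$, so $m=r$ since the weights span. The same lemma shows that $\ell_i'$ is nonzero on each nonzero sectorial vector in $E_{\chi_i}$.
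\end{proof}

Define $\tau\in\Rb^r$ by $\chi_i(\tau)=1$ for all $i$. Every nonzero weight satisfies $0<\chi(\tau)\le1$.

\subsection{Flats and slices}

\begin{lemma}\label{lem:flat}
We have $E_0=\Cb\hat z$ for a point $z=z(\omega)\in\Oc$. For any system as in Lemma~\ref{lem:simplex}, the map
\[
q(t)=z+\sum e^{\chi_i(t)}c_i
\]
satisfies $K(p(t),q(t))=o(\abs t)$. The Hausdorff distance between the images of $p$ and $q$ is bounded in terms of $\mu$, $L$, and the angle of the system.
\end{lemma}

\begin{proof}
Let $x_s=p(0)+e^s\sum c_i$. By \eqref{eq:osel}, $\norm{\hat x_s}_{p(s\tau)}\le e^{o(s)}$. Both halves of (C2) then give $\norm v_{p(s\tau)}\le e^{o(s)}\norm v_{x_s}$ for $v\in\Cb^d$. The right side decays exponentially by Lemma~\ref{lem:system}. So $E_0\cap\Cb^d=0$, and $E_0=\Cb\hat z$ for some $z$. By \eqref{eq:osel}, $z=\lim p(-s\tau)\in\Oc$.

By Lemma~\ref{lem:system}, $q$ takes values in $\Omega$. It is Lipschitz, and $\log\Real\ell_i(q(t))=\chi_i(t)$. So it is a quasi-isometric embedding, with constants depending only on $\mu$ and the angle.

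For $\abs t\le T$ and $0\le\sigma\le CT$, apply Lemma~\ref{lem:rank} to
\[
\tfrac12\big(p(t-\sigma\tau)+q(t)\big)\quad\text{and}\quad\tfrac12\big(p(t)+q(t-\sigma\tau)\big).
\]
Its hypothesis holds in the coordinates $\chi_i$, by \eqref{eq:growth}. The two maps agree at $\sigma=0$. If $C$ is large, then (C1) and (C4) show that at $\sigma=CT$ they are within distance one of $\frac12(z+q(t))$ and $\frac12(z+p(t))$ respectively. So these two points are $o(T)$ apart.

The first of them is $q(t-\tau\log2)$. The distance from the second to $p(t)$ is a measurable function of $\omega a_t$ and is Lipschitz in $t$. It is therefore $o(\abs t)$ by (E). This proves the first estimate, and (G3) gives the second.
\end{proof}

Since $NAo=D$, we obtain a uniform statement about \emph{all} points of $\Omega$. There is $R$ such that:
\begin{itemize}
\item[(U)] Each $y\in\Omega$ is within distance $R$ of a point $z'+c'$, where $z'=z(\omega n)$, $\omega n$ is generic, and $c'$ is the sum of the vectors of a $\kappa$-system for $\omega n$. The element $n$ may be chosen in any given conull subset of $N$.
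\end{itemize}

Let $E=\bigoplus_{\chi(\tau)=1}E_\chi$ and $\Cc=(\Omega-z)\cap E$.

\begin{lemma}\label{lem:slice}
The set $\Cc$ is a cone. Both $E$ and $\Cc$ depend only on $\Omega$. If $V=V(\Omega)\cap E$, then $E=V\oplus iV$.
\end{lemma}

\begin{proof}
\textbf{The slice is a cone.} Let $\mathcal K_\Cc$ be the Bergman kernel of $\Cc$ on the diagonal. By cocompactness, $\mathcal K_\Cc(w)$ is comparable to the reciprocal of the volume of $\{v\in E:\norm v_{z+w}<1\}$. So Lemma~\ref{lem:flat} gives
\[
\psi(t):=\log\mathcal K_\Cc(q(t)-z)+2\sum_{\chi(\tau)=1}\chi(t)\dim E_\chi=o(\abs t).
\]
Since $0\in\overline\Cc$, we have $\Cc\subset\lambda\Cc$ for $\lambda=\exp(1)$. Put $\delta=\log(\mathcal K_\Cc/\mathcal K_{\lambda\Cc})\ge0$. Then
\[
\delta(q(t)-z)=\psi(t)-\psi(t-\tau).
\]
By telescoping, the sum of these numbers over all $t$ with $\chi_i(t)\in\mathbb Z\cap[-T,T]$ is $o(T^r)$.

If $\Cc$ is not a cone, then $\lambda\Cc\setminus\Cc$ has interior, so $\delta>0$ everywhere. By ergodicity this would hold for almost every $\omega$. For a large fixed $R'$, let $\delta_0(\omega)>0$ be the minimum of $\delta(w)$ over $w\in\Cc$ with $K(z+w,\Phi(o))\le R'$.

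By Lemma~\ref{lem:flat}, each $p(t')$ with $\chi_i(t')\in\mathbb Z\cap[-T/2,T/2]$ is within $R'$ of one of the points $q(t)$ in our sum. Each $t$ is used a bounded number of times. The ergodic theorem for $\delta_0$ therefore bounds the sum below by a positive multiple of $T^r$. This contradiction shows that $\Cc$ is a cone.

\textbf{The slice depends only on $\Omega$.} Every vector in $\Cc$ is now sectorial. Conversely, a sectorial $w$ satisfies $\norm w_{p(s\tau)}\le e^{-s+o(s)}$ by Lemmas~\ref{lem:system} and~\ref{lem:flat}, and hence lies in $E$. So $E$ is the span of the sectorial vectors, and $\overline\Cc$ is its intersection with the recession cone.

\textbf{The slice is a tube.} Let $w$ represent an extreme ray of $\overline\Cc/V$. Apply (U) to $y=q(0)+Tw$. The slices through $z$ and $z'$ are translates of $\Cc$, so (C4) gives
\[
c'-e^{-2R}Tw\in\overline\Cc,\qquad q(0)-z+Tw-e^{-2R}c'\in\overline\Cc .
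\]
As $c'$ is $\kappa$-sectorial, the second inclusion shows that $c'/T$ is bounded. Let $c$ be a limit as $T\to\infty$. It is sectorial and, by the two inclusions, represents the same extreme ray as $w$.

Since $c$ is a positive multiple of $e^{i\kappa}c+e^{-i\kappa}c$, the image of $\Cb c$ in $E/V$ is a real line. Hence $\Cb c\cap V\ne0$, and $w\in V+iV$. The extreme rays span $E/V$, so $E=V+iV$. Finally $V\cap iV=0$, because $\Omega$ contains no complex line.
\end{proof}

\subsection{Identifying the slices}

\begin{lemma}\label{lem:roots}
After reordering, $\chi_i=2\eps_i$. Moreover $\iota_\omega V=J$. With the resulting identification $E=J_\Cb$, we have $\Cc=J\pm iP$.
\end{lemma}

\begin{proof}
The law of $\vf=\iota_\omega V$ is an $AN$-invariant probability measure on a Grassmannian of $\gf$. On a Grassmannian, every orbit of a unipotent or real diagonalizable one-parameter group converges. By Poincar\'e recurrence, $AN$ therefore normalizes the abelian subalgebra $\vf$.

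By \eqref{eq:iota}, the weights of $A$ on $\vf$ are the weights $\chi$ with $\chi(\tau)=1$. For these, $E_\chi$ is the complex span of $\iota_\omega^{-1}(\vf\cap\gf_\chi)$.

In particular zero is not a weight of $\vf$. Neither is a negative root, since a bracket with the opposite root space would produce weight zero. If $0\ne X\in\gf_{\eps_i-\eps_j}$, then $[X,[X,e_j]]\ne0$, so $X\notin\vf$. Thus $\vf\subset\nf_1$, and each $\chi_i$ has the form $\eps_k$ or $\eps_k+\eps_l$.

The element $u=\exp e_j$ centralizes $\vf$. So $\omega$ and $\omega u$ have the same spaces $E_{\chi_i}$. If $z(\omega u)=z(\omega)$, then Lemma~\ref{lem:flat} would put the distinct maximal flats $Ao$ and $uAo$ at finite Hausdorff distance, which is impossible. By \eqref{eq:shift}, some positive multiple of $\eps_j$ is therefore a weight.

This holds for every $j$, so the $\chi_i$ generate the positive orthant. After reordering, $\chi_i\in\{\eps_i,2\eps_i\}$. If $\chi_i=\eps_i$, then the ideal $\vf$ contains $\gf_{2\eps_i}$, although $2\eps_i$ is outside the simplex. Hence $\chi_i=2\eps_i$. Now $\chi(\tau)=1$ forces $\vf\subset J$, and equality holds because $\vf$ is an ideal containing every $e_i$.

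Write $\Cc=J+iP'$. For generic $\omega n$, the line $\Cb\Ad(n)e_r$ contains a nonzero sectorial vector. So one of $\pm\Ad(n)e_r$ lies in $\overline{P'}$. The linear part of the function $\ell_1$ of $\omega n$ restricts on $E$ to a nonzero multiple of $\ip{e_1,\Ad(n)^{-1}\,\cdot\,}$. So this form has no zero on $P'$. Both $N$-orbits are dense among the rays of primitive idempotents. Lemma~\ref{lem:cone} applies.
\end{proof}

The sign is constant by ergodicity. Complex conjugation preserves standardness, so we assume the sign is $+$.

\begin{lemma}\label{lem:siegel}
There is a polynomial automorphism $h$, with $h^{\pm1}$ of degree at most two, which maps $D$ onto $\Omega$ and intertwines the translations by $J$.
\end{lemma}

\begin{proof}
If $b=0$, then $E=\Cb^d$ and there is nothing more to prove. Assume $b>0$. Choose a complement $W'$ to $E$, and write points as $(Z,\zeta)\in J_\Cb\oplus W'$. By Lemma~\ref{lem:system}(1), $\Omega$ projects onto $W'$.

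\textbf{Step 1: the projections of the points $z(\omega n)$ are dense in $W'$,} even when $n$ is restricted to a conull set.

Let $\ell$ be a sum of $d$ positive functions with linearly independent linear parts. Fix $\zeta$, and choose $y_k\in\Omega$ over $\zeta$ such that $\Real\ell(y_k)$ tends to its infimum on this fiber. Let $z_k+c_k$ be given by (U). By (C4), $y_k-e^{-2R}c_k\in\Oc$, so $\Real\ell'(c_k)\to0$.

Choose $s_k\to\infty$ such that $\Real\ell(z_k+e^{s_k}c_k)$ stays bounded. By Lemma~\ref{lem:system}(2), the norm of $y_k-z_k-c_k$ at $z_k+e^{s_k}c_k$ tends to zero. By (C2), $y_k-z_k-c_k\to0$. This proves the claim.

\textbf{Step 2: a polynomial kernel.} Let $\ell_\omega$ be the function $\ell_1$, normalized by $\ell_\omega'(\iota_\omega^{-1}e_1)=-i$. Put $U=U_{\eps_1}$, and for $u\in U$ define
\[
f_\omega(u)=\ell_\omega(z(\omega u)).
\]
For fixed $u$, this function of $\omega$ is invariant under $a_t$ when $\eps_1(t)=0$. By the Mautner phenomenon, it is invariant under the root groups of all positive roots not proportional to $\eps_1$. These generate $N$, since $r\ge2$.

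Let $N_2\subset N_1$ be generated by the $U_{\eps_j}$ and $U_{\eps_i+\eps_j}$ with $j\ge2$. It is normal in $N_1$, and $N=N_2UN_0$. All weights have nonnegative coordinates. So \eqref{eq:shift} shows that $\ell_\omega$ is invariant under $N_2$ and that $z(\omega)$ is invariant under $N_0$. Consequently, for almost all $u'\in U$ and $n=n_2un_0$,
\begin{equation}\label{eq:kernel}
\ell_{\omega u'}(z(\omega n))=\ell_{\omega n_2u'}(z(\omega n_2u))=f_\omega(u'^{-1}u).
\end{equation}
The same identity holds with $n_2=n_0=1$. It shows that the left translates of $f_\omega$ span a finite dimensional space. Hence $f_\omega$ agrees almost everywhere with a real analytic function.

Write $u=\exp(X+se_1)$, and give $X\in\gf_{\eps_1}$ degree one and $s$ degree two. We have
\[
f_{\omega a_t}(u)=e^{-2\eps_1(t)}f_\omega(a_tua_{-t}).
\]
So $a_t$ multiplies a Taylor coefficient of degree $j$ by $e^{(j-2)\eps_1(t)}$. By Poincar\'e recurrence, $f_\omega$ is a homogeneous polynomial of degree two.

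\textbf{Step 3: $\Omega$ is defined by quadratic equations.} On $E$, the form $\ell'_{\omega u'}$ equals $-i\ip{e_1,\cdot}$. By Step 1 and \eqref{eq:kernel}, for $u'=\exp(X+se_1)$ we therefore have
\[
\Real\ell_{\omega u'}(Z,\zeta)=\ip{e_1,\Imag Z}+A_0(\zeta)+A_1(X,\zeta)+Q(X)+\gamma s .
\]
Here $A_0$ and $A_1$ are real affine in $\zeta$, $A_1$ is linear in $X$, and $Q$ is a quadratic form.

The right side is nonnegative on $\Oc$ for all $(X,s)$. So $\gamma=0$, and the minimum over $X$ is finite for every $\zeta$. This minimum has the form $\ip{e_1,\Imag Z}-H_1(\zeta)$, where $H_1$ is a real polynomial of degree at most two. It vanishes at $z(\omega n)$, as one sees by putting $u'=u$ in \eqref{eq:kernel}.

Apply this to finitely many generic $\omega n'$ for which the forms $\ip{e_1,\Ad(n')^{-1}\,\cdot\,}$ span $J^*$. We get a polynomial $H:W'\to J$ of degree at most two such that $\Imag Z=H(\zeta)$ at almost every $z(\omega n)$. The slice of $\Omega$ through such a point is its translate of $J+iP$. By Step 1,
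\[
\Omega=\{\Imag Z-H(\zeta)\in P\}.
\]
A holomorphic quadratic shear of $Z$ removes the pluriharmonic terms of $H$. It turns $\Omega$ into a Siegel domain over $P$ with a Hermitian map $B'$. This map is $P$-positive because $\Omega$ is convex and Kobayashi hyperbolic.

\textbf{Step 4: the Siegel domain is $D$.} Its automorphism algebra contains a two-step nilpotent algebra $\nf'$ with center $J$, a dilation $\delta$ acting on $\nf'$ with positive eigenvalues, and the generator $\varrho$ of the rotations of $\zeta$.

The homomorphism $\iota_\omega$ is the identity on $J$, so it is injective on $\nf'$. It maps $\nf'$ and $\varrho$ into the centralizer $\mf\oplus\nf_1$ of $J$, and it maps $\delta$ into the normalizer. The normalizer acts on the compact algebra $(\mf\oplus\nf_1)/\nf_1$ with imaginary eigenvalues. Hence $\iota_\omega\nf'\subset\nf_1$, and equality holds by dimension.

We obtain a real linear isomorphism $W'\to W$ which takes $\Imag B'$ to $\Imag B$. It takes multiplication by $i$ to a complex structure $I$ coming from $\mf$, which is therefore complex linear on $W$. On the $(-i)$-eigenspace of $I$ we would have $B'(\zeta,\zeta)=-B(\zeta,\zeta)$, contrary to positivity. So $I=i$ and $B'=B$.
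\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
By (G1), $h^{-1}\Phi$ is at bounded distance from an isometry $g$. This isometry centralizes $J$, so it is affine or conjugate affine. The map $h\circ g$ shows that $\omega$ is standard.
\end{proof}

\section{The boundary map}\label{sec:boundary}

We now pass from generic points to all points of $\Yb$. Fix a compact neighborhood $\mathcal U$ of the identity in $N$. Let $s$ be a random vector which has a density and lies in a compact subset of the open positive Weyl chamber. Given points $\omega_T\in\Yb$, let $\mu_T$ be the law of
\begin{equation}\label{eq:average}
\omega_T\,n\,a_{-Ts},\qquad n\text{ uniform in }\mathcal U .
\end{equation}
Every limit of $\mu_T$ as $T\to\infty$ is $A$-invariant. It is also $N$-invariant, since $a_{-Ts}n'a_{Ts}\to1$ for each $n'\in N$. By Theorem~\ref{thm:measure} it is carried by the standard points. Taking $\omega_T=\omega g$, passing to almost surely convergent subsequences, and using Fubini's theorem gives the following.

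\begin{lemma}\label{lem:blowup}
For every $\omega\in\Yb$ and almost every $g\in G$, there are $t_n$ with all $\eps_i(t_n)\to\infty$ such that $\omega ga_{-t_n}$ converges to a standard point.
\end{lemma}

The Kobayashi norms induce norms on $\bigwedge^j\Cb^d$. Put
\[
F_j(\omega,g)=\log\sup_{v\in\bigwedge^j\Cb^d\setminus\{0\}}\frac{\norm v_{\Phi(o)}}{\norm v_{\Phi(go)}}.
\]
This function is continuous and satisfies $F_j(\omega,gg')\le F_j(\omega,g)+F_j(\omega g,g')$. By (C4), $\abs{F_j(\omega,g)}\le C(1+K(o,go))$.

\begin{lemma}\label{lem:contract}
Let $j=1$ and $t=(1,\dots,1)$, or let $j=b+2$ and $t=(1,\dots,1,0)$. There are $T,\eta>0$ such that $a=a_{-Tt}$ satisfies
\[
\int_{\mathcal B}e^{\eta F_j(\omega,ga^m)}\,dg\le C_{\mathcal B}\,e^{-\eta m/2}
\]
for all compact $\mathcal B\subset G$, all $\omega\in\Yb$, and all $m\ge0$.
\end{lemma}

\begin{proof}
Write $F=F_j$. The linear map $a_{-Tt}$ contracts $\bigwedge^j\Cb^d$ by the factor $e^{-T}$ or more, and the points $a_{-Tt}o$ are bounded. So $F(\omega,a_{-Tt})\le C(\omega)-T$ at standard points.

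We claim that, for all large $T$ and all $\omega$, the mean of $F(\omega,na_{-Tt})$ over $n\in\mathcal U$ is at most $-T/4$. Suppose this fails for a sequence $\omega_T$. In \eqref{eq:average} take $s=\vartheta t+s'$, where $\vartheta$ is uniform in $[0,1]$ and $s'$ is uniform in a ball inside the open chamber with $\abs{s'}\le\epsilon$. Let $\mu$ be a limit of the $\mu_T$.

By Theorem~\ref{thm:measure} and dominated convergence, there is $T_0$ with $\int F(\cdot,a_{-T_0t})\,d\mu\le-T_0/2$. Subadditivity along the direction $t$ bounds the mean of $T^{-1}F(\omega_T,na_{-Tt})$ by
\[
T_0^{-1}\int F(\cdot,a_{-T_0t})\,d\mu_T+C\epsilon+o(1)\le-\tfrac12+C\epsilon+o(1).
\]
For small $\epsilon$ this is a contradiction, and the claim follows.

Let $N^t$ be the subgroup contracted by conjugation with $a_{-t}$. Choose $\mathcal U$ as a product of a neighborhood $\mathcal U^t\subset N^t$ and a subset of the centralizer of $a_t$. The second factor changes $F$ by $O(1)$. Fix a large $T$. The mean of $F(\omega,na)$ over $\mathcal U^t$ is then at most $-1$. So for small $\eta$ the mean of $e^{\eta F(\omega,na)}$ is at most $e^{-\eta/2}$, for every $\omega$.

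For independent uniform $n_1,\dots,n_m\in\mathcal U^t$, subadditivity now gives
\[
\mathbb E\,e^{\eta F(\omega,n_1a\cdots n_ma)}\le e^{-\eta m/2}.
\]
Write $n_1a\cdots n_ma=n^{(m)}a^m$. As $T$ is large, the density of $n^{(m)}$ is bounded below on a fixed neighborhood of the identity in $N^t$. Finally, $G$ is locally the product of $N^t$ and the opposite parabolic subgroup. For $g'$ in a compact subset of the latter, the elements $a^{-m}g'a^m$ are bounded. Covering $\mathcal B$ by translates of such a product neighborhood proves the lemma.
\end{proof}

\begin{proposition}\label{prop:beta}
For every $\omega=(\Omega,\Phi)\in\Yb$ there is a measurable map $\beta=\beta_\omega:\Sc\to\Oc$ with the following properties.
\begin{enumerate}
\item We have $\beta_{\omega g}=\beta_\omega\circ g$. If representatives converge, their boundary maps converge in measure. At a standard point, $\beta=h$ on $\Sc_0$.
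\item For almost every line $\Lambda$, there is a complex affine subspace of dimension at most $b+1$ which contains $\beta(\xi)$ for almost every $\xi\in\Lambda$.
\item The essential image of $\beta$ lies in no complex hyperplane.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Use the first case of Lemma~\ref{lem:contract}, and set
\[
\beta(g\xi_0)=\lim_{m\to\infty}\Phi(ga^mo).
\]
Consecutive terms differ by at most $Ce^{F_1(\omega,ga^m)}$ in the norm at $\Phi(o)$. So the limit exists almost everywhere, and the convergence in measure is uniform in $\omega$. Points at bounded distance from $ga^mo$ give the same limit. Hence the limit depends only on $g\xi_0$, and all the statements in (1) follow.

(2) Use the second case of Lemma~\ref{lem:contract}. Now $a$ fixes $\Lambda_0$ pointwise. Choose independent random elements $g\in G$, $n\in N^t$, and $\xi_1,\dots,\xi_{b+3}\in\Lambda_0$, with bounded, compactly supported densities. The law of $g_m=ga^mna^{-m}$ converges in total variation to that of $g$, and
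\[
\beta_\omega(g_m\xi_k)=\beta_{\omega ga^m}(n\xi_k).
\]
The point $n\xi_k$ has an absolutely continuous law on $\Sc$. By (1) and compactness of $\Yb$, the differences of the points $\beta_\omega(g_m\xi_k)$ are therefore bounded in probability in the norm at $\Phi(ga^mo)$.

Since $F_{b+2}(\omega,ga^m)\to-\infty$ in probability, the exterior product of any $b+2$ of these differences tends to zero in probability in the fixed norm at $\Phi(o)$. So the points $\beta_\omega(g\xi_k)$ are almost surely affinely dependent. This gives (2).

(3) Otherwise Lemma~\ref{lem:blowup} and (1) would put $h(\Sc_0)$ in a hyperplane for some standard point. But $\Sc_0$ is a set of uniqueness for polynomials.
\end{proof}

\section{The boundary map on lines}\label{sec:lines}

\subsection{Regularity near a standard point}

Let $h$ belong to a standard point. A line $\Lambda$ meeting $\Sc_0$ is a real hypersurface in an affine $(b+1)$-plane. By Proposition~\ref{prop:beta}(2) and continuity, $h$ maps this plane into an affine plane $\Pi(\Lambda)$. The image of any open piece of $\Lambda\cap\Sc_0$ spans $\Pi(\Lambda)$.

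Take $0\ne X\in\gf_{\eps_1-\eps_r}$. This linear vector field maps $\Pi_0$ injectively into a complement of $\Pi_0$. We have
\[
\Pi(\exp(sX)\Lambda_0)=h(\xi_0)+dh_{\xi_0}(\exp(sX)\Pi_0).
\]
It follows that:
\begin{itemize}
\item[(N)] The normal velocity of this family of planes at $s=0$ is an injective affine function on $\Pi(\Lambda_0)$, vanishing at $h(\xi_0)$.
\end{itemize}
In particular, if $\Lambda$ ranges over a nonempty open set of lines through $\xi\in\Sc_0$, the planes $\Pi(\Lambda)$ have only $h(\xi)$ in common.

\begin{proposition}\label{prop:lip}
Suppose representatives of $\omega_n$ converge to a standard pair with map $h$. On any compact subset of $\Sc_0$, the maps $\beta_n=\beta_{\omega_n}$ agree almost everywhere with Lipschitz maps for large $n$, and these converge to $h$ in the Lipschitz norm.
\end{proposition}

\begin{proof}
\textbf{Step 1: a functional equation.} Let $O_0\subset\Sc_0$ be a nonempty open set. We claim that for each $\xi\in\Sc_0$ there are $\xi_1,\dots,\xi_k\in O_0$ and a smooth map $\Psi$, defined near $(h(\xi_1),\dots,h(\xi_k))$, with the following property. If $\beta$ satisfies Proposition~\ref{prop:beta}(2), then
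\begin{equation}\label{eq:functional}
\beta(g\xi)=\Psi(\beta(g\xi_1),\dots,\beta(g\xi_k))
\end{equation}
for almost every $g$ for which the right side is defined.

This is trivial for $\xi\in O_0$. Suppose it holds on an open set $O$, and $\xi$ lies on a line which meets $O$ away from $\xi$. Then an open set of lines through $\xi$ meets $O$. By (N), finitely many of their planes have only $h(\xi)$ in common. On each of these lines choose $b+2$ points of $O$ whose images under $h$ are affinely independent.

For almost every $g$, the point $\beta(g\xi)$ lies in the affine span of the values of $\beta$ at each translated group of points. While these values are near those of $h$, the spans have at most one common point. The method of least squares gives a smooth formula for it. So the claim holds at $\xi$. The set of all such $\xi$ is open, and chains of lines reach all of $\Sc_0$. The claim follows by induction.

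\textbf{Step 2: uniform convergence.} Let $O\Subset\Sc_0$ be open, and fix $\xi\in\overline O$. Let $Q$ be its stabilizer. Choose $O_0\Subset O$ inside the open orbit of $Q$. The maps $q\mapsto gq\xi_j$ from $Q$ to $\Sc$ are then submersions. In \eqref{eq:functional} we may replace $g$ by $gq$ without changing the left side.

Let $g$ and $q$ range over small fixed neighborhoods of the identity. Since $\beta_n\to h$ in measure, for each $\epsilon>0$ and all large $n$ the following holds. For almost every $g$, a set of $q$ of positive measure satisfies $\abs{\beta_n-h}(gq\xi_j)<\epsilon$ for all $j$. Equation \eqref{eq:functional} holds for $h$ as well, so $\abs{\beta_n-h}(g\xi)\le C\epsilon$. After taking a finite cover, we see that $w=\beta_n-h$ tends to zero in $L^\infty$ on a neighborhood of $\overline O$.

\textbf{Step 3: the Lipschitz bound.} Subtract the equations for $\beta_n$ and $h$, expand $\Psi$, and average over $q$ against a smooth cutoff. This gives
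\[
w(g\xi)=\int_O\mathsf k(g,\xi')w(\xi')\,d\xi'+\int\mathsf R\big(g,q,w(gq\xi_1),\dots,w(gq\xi_k)\big)\,dq .
\]
Here $\mathsf k$ and $\mathsf R$ are smooth and independent of $n$, and $\mathsf R$ vanishes to second order in the values of $w$.

For $\gamma\in G$ near the identity, compare this formula at $\gamma g$ and at $g$. Using the finite cover again, we get
\[
\norm{w\circ\gamma-w}_{L^\infty(O)}\le C\norm w_\infty\Big(\operatorname{dist}(\gamma,1)+\norm{w\circ\gamma-w}_{L^\infty(O)}\Big).
\]
For large $n$ the last term can be absorbed on the left. This proves the proposition.
\end{proof}

By Lemma~\ref{lem:blowup}, every $\beta_\omega$ is therefore locally Lipschitz on an open subset of $\Sc$ of full measure. We use this continuous version from now on.

\subsection{Extension to the faces}

\begin{proposition}\label{prop:faces}
Let $(\Omega,\Phi)\in\Yb$. If $b=0$, assume that $\Omega$ is not a tube. After possibly replacing $\Omega$ by its complex conjugate, the following holds. For almost every line $\Lambda$ and every positive $\ell$, the function $(1+\ell\circ\beta)^{-1}$ on $\Lambda$ is the boundary value of a bounded holomorphic function on the face bounded by $\Lambda$.
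\end{proposition}

\begin{proof}
Choose $g_0$ and $t_n$ as in Lemma~\ref{lem:blowup}. Let $\Omega_n$ and $\beta_n$ belong to convergent representatives of $\omega g_0a_{-t_n}$, and let $h$ belong to the limit. We first prove the conclusion for $\beta_n$, with $n$ large, on almost every line meeting a small neighborhood $O$ of $\xi_0$. The extension will be holomorphic if $h$ is holomorphic, and anti-holomorphic otherwise. By conjugation, assume the former.

The set of lines through $\xi_0$ is compact, and the linear automorphisms of $D$ are transitive on it. So it is enough to treat the lines $g\Lambda_0$ with $g$ near the identity.

\textbf{Step 1: linear equations.} Choose $b+2$ points $\xi_j\in\Lambda_0\cap\Sc_0$ whose images under $h$ are affinely independent. For $y\in\Cb^{b+2}$ with $\sum y_j=1$, put
\[
M_n(g)y=\sum y_j\beta_n(g\xi_j).
\]
By Proposition~\ref{prop:lip}, $M_n$ converges in the Lipschitz norm to the corresponding map for $h$. For almost every $g$, it is differentiable at $g$, and $\beta_n(g\xi)=M_n(g)y(\xi)$ for almost every $\xi\in\Lambda_0$ and some function $y$.

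For almost every $(g,\xi)$, the point $\beta_n(g\xi)$ lies in the image of $M_n(gq)$ for almost every $q$ near the identity which fixes $\xi$. By continuity this holds for all such $q$. Let $X$ be as in (N), and write $\xi=u\xi_0$ with $u\in U_{\eps_r}$. The field $\Ad(u)X$ vanishes at $\xi$. Differentiating along it gives
\begin{equation}\label{eq:jacobi}
\big((\Ad(u)X)M_n\big)(g)\,y(u\xi_0)\ \text{ is tangent to the image of }M_n(g).
\end{equation}
This is a system of affine equations for $y$, with coefficients polynomial in $u$. By (N), its linear part is injective at $u=1$ when $n$ is large and $g$ is near the identity. Note that \eqref{eq:jacobi} holds on almost all of $\Lambda_0$, and not only near $\xi_0$.

\textbf{Step 2: the case $b=0$.} Here $u=\exp(se_r)$ and $\Ad(u)X=X+s[e_r,X]$. One scalar component of \eqref{eq:jacobi} reads $\phi(y)+s\psi(y)=0$, where $\phi$ and $\psi$ are affine functions on a complex line.

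For $h$ we can choose this component with $\phi$ nonconstant, by (N). Then $\phi$ and $\psi$ are linearly independent, because $y$ is not constant. This persists under perturbation. Hence $s\mapsto\beta_n(g(se_r))$ is a M\"obius map into a complex line, and it is close to the map $s\mapsto h(se_r)$. Its image is a circle or a straight line in $\overline{\Omega_n}$.

Suppose the image is straight for a set of lines of positive measure. By Fubini's theorem, there is a point $\xi$ near $\xi_0$ at which $d\beta_n$ exists and is injective, and through which a positive measure set of these lines passes. Their tangent directions span $T_\xi\Sc$, and $d\beta_n$ maps these directions into $V(\Omega_n)$. So $\Omega$ is a tube, contrary to our assumption.

Thus the image is almost always a circle. By convexity, the disk it bounds lies in $\overline{\Omega_n}$. The point $h(-ie_r)$ is outside the closure of the limit domain, so our M\"obius map sends $-i$ outside $\overline{\Omega_n}$. It therefore maps the upper half-plane onto that disk, as required.

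\textbf{Step 3: the case $b>0$.} We first check that $\beta_n$ is CR along lines near $\xi_0$.

Suppose that $\beta\circ g_0$ is differentiable at $\xi_0$, as it is for almost every $g_0$. Fix $\xi\in\Lambda_0\cap\Sc_0$, and write $\beta_n(\xi)=\sum y_j^n(\xi)\beta_n(\xi_j)$ with $\sum y_j^n=1$. The same relation holds for $\beta\circ g_0a_{-t_n}$. The coefficients converge to functions $y_j$ which are holomorphic on $\Pi_0$.

On $\Pi_0$ we have $a_{-t_n}(Z,\zeta)=(\lambda_n^2Z,\lambda_n\zeta)$ with $\lambda_n\to0$. Subtract $\beta(g_0\xi_0)$ from the relation, divide by $\lambda_n$, and take the limit. We find that the differential of $\beta\circ g_0$ is complex linear on $W_r$.

In general, then, for almost every pair $\xi\in\Lambda$, the differential $d\beta_\xi$ is either linear or conjugate linear on the maximal complex subspace of $T_\xi\Lambda$. Near $\xi_0$ the differential of $\beta_n$ is close to $dh$, so it is linear there.

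By \eqref{eq:jacobi} and Cramer's rule, $\beta_n\circ g$ is a real rational map on $\Lambda_0$. It is CR on an open set, so it is the restriction of a holomorphic rational map on $\Pi_0$. Identify the face with the unit ball, and let $f$ be the composition of this rational map with a positive $\ell$. Then $\Real f\ge0$ at the points of the sphere where $f$ is defined.

Suppose $f$ takes a value with negative real part in the ball. An irreducible component of the level hypersurface remains connected and unbounded after the indeterminacy set is removed. So it meets the sphere at a point where $f$ is defined, a contradiction. Thus $(1+f)^{-1}$ is bounded on the ball, and hence holomorphic.

\textbf{Step 4: the sign.} We have shown that almost every point of $\Sc$ has a neighborhood such that almost all lines meeting it have extensions of one type, holomorphic or anti-holomorphic. The map $\beta$ is nonconstant on these lines, so the type is well defined.

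On the space of pairs $\xi\in\Lambda$, the type is thus almost everywhere a function of $\xi$, and also a function of $\Lambda$. As a function on $G$ it is invariant under two distinct maximal parabolic subgroups. These generate $G$, so the type is constant.
\end{proof}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:main}

By (G1), it is enough to show that $\Omega$ is biholomorphic or anti-biholomorphic to $D$.

\medskip
\noindent\textbf{Case 1:} $b=0$ and $\Omega$ is a tube.

Put $V=V(\Omega)$. By the construction of $\beta$,
\[
\beta(\exp(\iota_\omega v)\xi)=\beta(\xi)+v\qquad(v\in V).
\]
Choose $\xi\in\Sc_0=J$ near which $\beta$ is continuous. No nonzero field in $\iota_\omega V$ vanishes at $\xi$. So $v\mapsto\exp(\iota_\omega v)\xi$ is a local diffeomorphism at $0$. Identify $V$ with $J$ by its differential at $0$. Since $\iota_\omega V$ is abelian, the differential at every nearby point then lies in the structure group of $J$.

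The Liouville theorem for simple Euclidean Jordan algebras of rank at least two~\cite{Ber} says that such a smooth map extends to an element of the conformal group. Thus $\iota_\omega V$ is conjugate to $J$ under the conformal group. It is also conjugate to $J$ under $G$, because $G$ is transitive on $\Sc$. Changing $\Phi$ by an element of $G$ and choosing coordinates, we may assume that $V=J$ and that $\iota_\omega$ is the identity on $J$.

The Kobayashi norms of a tube are invariant under conjugation of vectors. So \eqref{eq:iota} gives $\norm v_{\Phi(x)}\asymp k_D(x;v)$ for all $v\in J_\Cb$. For $Y\in P$, it follows by summing a geometric series that $z=\lim_{s\downarrow0}\Phi(isY)$ exists, is independent of $Y$, and satisfies
\[
\norm{\Phi(iY)-z}_{\Phi(iY)}\le C .
\]
Let $p$ be a primitive idempotent and take $Y=e+(\lambda-1)p$. In the Peirce decomposition of $p$,
\[
\norm v_{\Phi(iY)}\asymp\lambda^{-1}\abs{v_1}+\lambda^{-1/2}\abs{v_{1/2}}+\abs{v_0}.
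\]
Let $\lambda\to\infty$ and use (C1). The recession cone contains a disk in $\Cb p$, and hence one of $\pm ip$. Now let $\lambda\to0$ and apply (C2) to $p$ at $\Phi(iY)$. After multiplication by $\lambda$, the resulting positive functions subconverge to a nonzero multiple of $\ip{p,\cdot-z}$. Lemma~\ref{lem:cone} gives $\Omega=z+J\pm iP$.

\medskip
\noindent\textbf{Case 2:} $b>0$, or $\Omega$ is not a tube.

We may assume the conclusion of Proposition~\ref{prop:faces}. Pass to the Harish-Chandra realization of $D$, with $o=0$. Let $\nu$ be the probability measure on $\Sc$ invariant under the stabilizer $G_o$. The Poisson integral of $\varphi\in L^\infty(\Sc)$ is
\[
\mathcal P\varphi(go)=\int\varphi(g\xi)\,d\nu(\xi).
\]
It has boundary values $\varphi$, and bounded holomorphic functions are the Poisson integrals of their boundary values~\cite{Kor}.

Let $\varphi=(1+\ell\circ\beta)^{-1}$ with $\ell$ positive. The Poisson kernel is
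\[
1+\tfrac{2d}r\Real\ip{x,\xi}+O(\abs x^2),
\]
so $\bar\partial\mathcal P\varphi(0)$ is a multiple of $\int\varphi(\xi)\xi\,d\nu$. Write $\xi=k(e_1+\dots+e_r)$ with $k\in G_o$, where the $e_j$ now span a maximal polydisk. Each circle
\[
\theta\mapsto k\Big(e^{i\theta}e_j+\sum_{l\ne j}e_l\Big)
\]
bounds a central disk in the face of a line. For almost every $k$, the function $\varphi$ extends holomorphically to that disk. So its integral against $e^{i\theta}$ vanishes.

Averaging over $k$ and summing over $j$ gives $\bar\partial\mathcal P\varphi(0)=0$. The same argument applies to $\varphi\circ g$ for every $g$. Thus $\mathcal P\varphi$ is holomorphic. It has positive real part, since $\varphi$ does.

Choose $d$ positive functions with linearly independent linear parts. They determine a holomorphic map $h:D\to\Cb^d$ by
\begin{equation}\label{eq:h}
(1+\ell\circ h)^{-1}=\mathcal P\big((1+\ell\circ\beta)^{-1}\big).
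\end{equation}
Polynomial identities between boundary values of bounded holomorphic functions persist in $D$. So \eqref{eq:h} holds for every positive $\ell$. Its right side lies in the disk $\abs{w-\frac12}\le\frac12$, and hence $h(D)\subset\Oc$.

We claim that $h(D)\subset\Omega$ and that $K(h,\Phi)$ is bounded. If not, the failure is witnessed by a sequence $g_no$. Choose affine maps $A_n$ so that $(A_n\Omega,A_n\Phi g_n)$ subconverges to $(\Omega_\infty,\Phi_\infty)$, with boundary map $\beta_\infty$.

Each positive function $\ell$ of $\Omega_\infty$ is a limit of positive functions of $A_n\Omega$. By \eqref{eq:h} and convergence in measure, $A_nh(g_no)$ converges to a point $x\in\overline{\Omega_\infty}$ such that
\[
(1+\ell(x))^{-1}=\int(1+\ell\circ\beta_\infty)^{-1}\,d\nu
\]
for all such $\ell$. If $x$ were on the boundary, we could choose a nonconstant $\ell$ with $\ell(x)=0$. Then $\ell\circ\beta_\infty=0$ almost everywhere, contrary to Proposition~\ref{prop:beta}(3). So $x\in\Omega_\infty$. Continuity of the Kobayashi distance now contradicts the choice of $g_n$, and proves the claim.

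Therefore $h:D\to\Omega$ is properly homotopic to the proper homotopy equivalence $\Phi$. It is a proper holomorphic map of degree one, hence a biholomorphism. \qed

\section{The proofs of Theorems~\ref{thm:bounded} and~\ref{thm:local}}\label{sec:applications}

The domain $D$ is biholomorphic to its complex conjugate. So in Theorem~\ref{thm:main} the domain $\Omega$ is always biholomorphic to $D$.

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Mok and Tsai~\cite{MT} proved that a bounded convex domain biholomorphic to $D$ is affinely equivalent to its Harish-Chandra realization. Combine this with Theorem~\ref{thm:main}. The converse is clear.
\end{proof}

\begin{remark}
Mok and Tsai also showed that every unbounded convex realization of $D$ is an affine image of a partial Cayley transform. So the convex domains quasi-isometric to $D$ form exactly $r+1$ affine equivalence classes.
\end{remark}

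\begin{proof}[Proof of Theorem~\ref{thm:local}]
Suppose there are counterexamples $(\Omega_n,x_n)$ with radii tending to infinity. After applying affine maps and passing to a subsequence, they converge to some $(\Omega,x)\in\Xb_{d,0}$. By continuity of the Kobayashi distance, the given maps subconverge on a net in $D$, and the limit extends to a quasi-isometry $D\to\Omega$.

By Theorem~\ref{thm:main} and homogeneity, $(\Omega,x)$ is biholomorphic to $(D,o)$. Then $f(\Omega_n,x_n)\to f(D,o)$, a contradiction.
\end{proof}

\end{document}
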